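\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tb}{\mathtt{tb}}
\newcommand{\rot}{\mathtt{rot}}

\begin{document}

\title[Instability of tightness]{Instability of tightness, and overtwisted neighbourhoods of tight contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed tight contact three-manifolds whose product with the standard Liouville plane is overtwisted. Hence the converse to the theorem of Casals, Murphy and Presas on large neighbourhoods of overtwisted submanifolds is false. The examples have non-vanishing Heegaard Floer contact invariants, and include infinitely many Seifert fibred and infinitely many hyperbolic manifolds. They come from a general flexibility result. Remove from an overtwisted three-manifold a Legendrian link whose components have been stabilised three times, with mixed signs. What remains may be tight, but its product with $T^*\R$ is always overtwisted.
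\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Instability of tightness}

This article concerns the behaviour of tightness under the simplest operation that raises the dimension of a contact manifold $(M,\ker\alpha)$, namely the passage to the product
$$\left(M\times\C,\ \ker\left(\alpha+\tfrac12r^2d\theta\right)\right).$$
The product is also known as the stabilisation of $M$, see \cite{BEM}, but we will reserve that word for Legendrians. Its subsets $M\times D^2(R)$ are the models for neighbourhoods of $M$ as a codimension two contact submanifold with trivial normal bundle.

Niederkr\"uger--Presas \cite{NP} discovered that the radius matters: large neighbourhoods of overtwisted three-manifolds obstruct fillability. After Borman--Eliashberg--Murphy \cite{BEM} had defined overtwistedness in all dimensions, Casals--Murphy--Presas \cite[Theorem 3.2]{CMP} proved that
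\begin{equation}\label{eq:cmp}
M\text{ is overtwisted}\ \Longrightarrow\ M\times D^2(R)\text{ is overtwisted for }R\gg0.
\end{equation}
Small neighbourhoods are tight, by work of Hern\'andez-Corbato--Mart\'in-Merch\'an--Presas \cite{HMP} and Gironella \cite{Gironella}. For recent quantitative results on products of overtwisted manifolds, see del Pino--Nakamura \cite{dPN}.

The question that we address is whether \eqref{eq:cmp} can be reversed or, equivalently, whether the product of a tight contact manifold with $\C$ is tight. To our knowledge this has been open, and no overtwisted disc has previously been found in such a product. The next two remarks describe what was known.

\begin{remark}\label{rem:fillable}
If $M$ has a Liouville filling $W$, then $M\times\C$ embeds into the ideal boundary of the product of the completion of $W$ with $\C$. It is therefore tight. Consequently, a counterexample has to be tight for a reason other than Liouville fillability.
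\end{remark}

\begin{remark}
The closest earlier results concern tight three-manifolds that are algebraically overtwisted, which means that their contact homology vanishes. The first examples are due to Avdek \cite{Avdek}, and many more were found by Li--Zhou \cite{LZ} and Avdek--Li--Zhou \cite{ALZ}. These theorems establish the vanishing of an invariant; they do not produce overtwisted discs in the product.
\end{remark}

Our main result answers the question in the negative.

\begin{thm}\label{thm:main}
There exist closed tight contact three-manifolds $(M,\xi)$ such that, for any contact form for $\xi$, the product $M\times D^2(R)$ is overtwisted when $R$ is sufficiently large. The Ozsv\'ath--Szab\'o invariant of $\xi$ can be taken to be non-zero, and $M$ can be taken to be
\begin{itemize}
\item the $(-N)$-surgery on the negative torus knot $T_{5,-7}$, for any $N\ge39$; or
\item any one of an infinite family of hyperbolic manifolds.
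\end{itemize}
\end{thm}

\begin{cor}\label{cor:liouville}
For $(M,\ker\alpha)$ as in Theorem \ref{thm:main}, and any complete Liouville manifold $(W,\lambda)$ of positive dimension, $(M\times W,\ker(\alpha+\lambda))$ is overtwisted. In particular, so is $M\times T^*S^1$.
\end{cor}

\subsection{Flexibility in the complement of a stabilised link}

For an oriented Legendrian link $K$, we write $K^\sharp$ for the result of stabilising each component twice positively and once negatively. Reversing the orientation of a component interchanges the two signs. Thus, any link obtained by stabilising each component at least three times, using both signs, is of the form $K^\sharp$.

\begin{thm}\label{thm:complement}
Let $K$ be an oriented Legendrian link in a connected overtwisted contact three-manifold $Y$. Then $(Y\setminus K^\sharp)\times T^*\R$ is overtwisted. Hence $M\times T^*\R$ is overtwisted whenever $M$ is obtained by contact surgery on $K^\sharp$.
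\end{thm}

This can be viewed as a flexible counterpart of Menke's theorem \cite{Menke}, which implies that Legendrian surgery on a knot that is stabilised with both signs never turns an overtwisted manifold into a Liouville fillable one. Such a surgery can nevertheless be tight, and this is how Theorem \ref{thm:main} follows; see Section \ref{sec:examples}. The tightness is not new. It is an instance of a criterion of Lisca--Stipsicz \cite{LS3}, and the knots that we use are among the non-loose torus knots studied by Matkovi\v{c} \cite{Matkovic} and Etnyre--Min--Mukherjee \cite{EMM}.

Theorem \ref{thm:complement} is obtained by applying the following statement to the standard Legendrian unknot.

\begin{thm}\label{thm:loose}
Let $\Lambda\cup K$ be a Legendrian link in a contact three-manifold $Y$, where $\Lambda$ is a knot and $K$ is oriented. Form $K^\sharp$ by stabilising in the complement of $\Lambda$. If $\Lambda$ is stabilised as a knot in $Y$, that is, when $K$ is disregarded, then $\Lambda\times0_\R$ is loose in $(Y\setminus K^\sharp)\times T^*\R$.
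\end{thm}

The key idea is taken from the work \cite{DG} of Dimitroglou Rizell--Golovko on the instability of Legendrian knottedness. They observed that, if a Legendrian knot is built in a thin neighbourhood of a stabilised arc, then the position of the arc can be changed after passing to a product. The reason is that the product of the arc is loose, and thus obeys Murphy's $h$-principle \cite{Murphy}. In our situation the obstacle $K^\sharp\times T^*\R$ has codimension two, so that this $h$-principle does not apply to it. Instead we apply it to auxiliary arcs that run from $\Lambda$ to $K^\sharp$. The proof rests on two facts:
\begin{enumerate}
\item Passing $\Lambda$ through $K$ can be realised, after three stabilisations of $K$, inside an arbitrarily thin neighbourhood of a \emph{stabilised} Legendrian arc $\eta$ (Proposition \ref{prop:arc}); and
\item A loose chart for $\Lambda\times0_\R$ can be moved off $\eta\times0_\R$, after which it survives the passage (Lemma \ref{lem:avoid}).
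\end{enumerate}
The stabilisations of $K$ are not used up in the process, which is why three of them suffice for any number of passages.

\begin{remark}
Stabilisations of a single sign do not suffice in Theorem \ref{thm:complement}, however many there are. Let $Y$ be the overtwisted manifold obtained by contact $(+1)$-surgery on the stabilised unknot $S_-^mU$, $m\ge1$, and let $K\subset Y$ be a push-off of this knot. By the destabilisation property of positive contact surgeries from \cite{LStransverse}, Legendrian surgery on $S_-^mK$ yields the standard $S^1\times S^2$, to which Remark \ref{rem:fillable} applies. We do not know whether one stabilisation of each sign is enough.
\end{remark}

\section{Preliminaries}

Here we collect the five-dimensional flexibility results that will be used, and set up a notation in which our isotopies of fronts can be checked letter by letter. Contact manifolds are coorientable, but need not be compact.

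\subsection{Products and loose charts}\label{sec:products}

We endow $Y\times T^*\R$ with the contact form $\alpha-p\,dq$, and denote the zero-section by $0_\R$. A contact embedding $\phi\colon(Y,\alpha)\to(Y',\alpha')$ with $\phi^*\alpha'=g\alpha$ lifts to the contact embedding
\begin{equation}\label{eq:lift}
Y\times T^*\R\to Y'\times T^*\R,\qquad(x,q,p)\mapsto(\phi(x),q,g(x)p),
\end{equation}
which takes $A\times0_\R$ to $\phi(A)\times0_\R$ for every subset $A$. In particular, the product does not depend on the contact form. When $Y$ is closed, with Reeb flow $\rho^t$, and $f$ is a function on a manifold $W$, then
\begin{equation}\label{eq:reeb}
(x,w)\mapsto(\rho^{f(w)}(x),w)\quad\text{pulls back}\quad\alpha+\lambda\quad\text{to}\quad\alpha+\lambda+df
\end{equation}
for any one-form $\lambda$ on $W$. Taking $f=pq/2$ identifies $Y\times\C$ with $Y\times T^*\R$.

Let $Q\subset(\R^3,dz-y\,dx)$ be an open unit cube, and $\gamma\subset Q$ a properly embedded Legendrian arc whose front is a standard zig-zag. A Legendrian knot or arc is \textbf{stabilised} in an open set if that set contains a contact copy of $Q$ which meets the Legendrian precisely in $\gamma$. Following \cite{Murphy}, a \textbf{loose chart} for a connected Legendrian surface $L$ is an open set $B$ such that $(B,B\cap L)$ is contactomorphic to
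$$\left(Q\times\{|q|,|p|<a\},\ \gamma\times\{|q|<a,\ p=0\}\right)$$
for some $a>1$. The surface is \textbf{loose} if it has such a chart. We note three immediate properties.
\begin{itemize}
\item The pair $(B,B\cap L)$ is diffeomorphic to $(\R^5,\R^2)$.
\item Since the condition on $a$ is open, $B$ contains a loose chart $B'\Subset B$, i.e.~one with compact closure in $B$.
\item If $\Lambda$ is stabilised in $O\subset Y$, then $\Lambda\times0_\R$ has a loose chart in $O\times T^*\R$, by \eqref{eq:lift}.
\end{itemize}

We need the $h$-principle in its compactly supported form; see also \cite[Section 7.7]{CE} and \cite[Section 2]{EM}.

\begin{thm}[\cite{Murphy}]\label{thm:murphy}
The following holds for proper embeddings of a connected surface into a contact five-manifold.
\begin{enumerate}
\item A formal Legendrian embedding that is genuine outside of a compact set is formally isotopic, with compact support, to an arbitrarily $C^0$-close loose Legendrian embedding.
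\item Two loose Legendrian embeddings that are formally isotopic with compact support are related by a compactly supported contact isotopy.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:move}
Let $E$ be a properly embedded loose Legendrian plane in a contact five-manifold $X$, and let $F\subset X$ be closed. If $E$ can be made disjoint from $F$ by a compactly supported smooth isotopy, then this can also be done by a compactly supported contact isotopy.
\end{cor}
\begin{proof}
The smooth isotopy lifts to a compactly supported formal Legendrian isotopy. Part (1) of Theorem \ref{thm:murphy} continues it to a loose Legendrian that is still disjoint from $F$. Now apply Part (2).
\end{proof}

Overtwistedness will be detected by the following criterion.

\begin{thm}[{\cite[Theorem 1.1]{CMP}}]\label{thm:cmp}
A contact manifold of dimension at least five is overtwisted if and only if the standard Legendrian unknot in a Darboux chart is loose in it.
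\end{thm}

\subsection{Standard moves for front diagrams}\label{sec:moves}

We record the front of a Legendrian tangle in $\R^3$ as a word, read from left to right, with the strands numbered from the top. The letter $\sigma_i$ is a crossing of the strands $i$ and $i+1$. The letter $r_i$ is a right cusp that joins these two strands, and $l_i$ is a left cusp whose branches become the strands $i$ and $i+1$. We write $\simeq$ for Legendrian isotopy relative to the ends.

The zig-zag on a single strand, and its two-copy (its union with a small translate in the $z$-direction), are
$$Z=l_2r_1\quad\text{and}\quad Z^{(2)}=l_3l_5\sigma_4\sigma_2r_1r_1.$$
Inserting $Z$ into an oriented strand is a stabilisation, whose sign depends on whether the strand points to the right or to the left. We use the following moves.

\emph{Move F--0: Planar isotopy.} Two consecutive letters commute, with the evident shift of indices, when one of them takes place entirely above the other.

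\emph{Move F--I: Passing a strand across a cusp.} The second Legendrian Reidemeister move gives
$$\sigma_i\sigma_{i+1}r_i\simeq r_{i+1}\quad\text{and}\quad l_{i+1}\sigma_i\sigma_{i+1}\simeq l_i.$$

\emph{Move F--II: Sliding a tangle through a zig-zag.} If $P$ has two ends on each side, then $PZ^{(2)}\simeq Z^{(2)}P$. Indeed, both sides are the satellite of the arc $Z$ with pattern $P$ in the sense of \cite{NT}, and they differ by a translation of the pattern in a standard neighbourhood $J^1\R$ of that arc. For the same reason $Z^{(2)}r_1\simeq r_1$.

\emph{Move F--III: Merging two zig-zags.} Let $Z_2=l_3r_2\,l_2r_1$ be the tangle of two parallel strands with one copy of $Z$ inserted into each. Then
$$Z_2\simeq\sigma_1Z^{(2)}\sigma_1.$$
Relations of this kind are familiar from the theory of Legendrian satellites, see \cite{EV}. This one follows from F--0 and F--I:
\begin{align*}
\sigma_1\,l_3l_5\sigma_4\sigma_2r_1r_1\,\sigma_1&\simeq l_3\,(l_5\sigma_4\sigma_5)\,(\sigma_1\sigma_2r_1)\,r_1\\
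&\simeq l_3l_4r_2r_1\simeq l_3r_2l_2r_1.
\end{align*}

\section{Crossing changes from stabilised arcs}

This section is entirely three-dimensional. We first put the passage of a Legendrian knot through $K$ in a normal form, and then transfer stabilisations from $K$ to an arc along which the passage takes place.

\subsection{The two resolutions of a double point}\label{sec:resolutions}

Suppose that a Legendrian knot $\Lambda_0$ meets the oriented Legendrian link $K$ in a single point, at which the tangent lines are distinct. Choose a Darboux chart centred at this point in which $K$ is the $x$-axis. Then $y$ is a coordinate on $\Lambda_0$ near the origin. Any Legendrian arc with that property has the form
$$\Gamma_w=\{(-w'(y),\ y,\ w(y)-yw'(y))\}$$
for a function $w$, and it meets $K$ if and only if $w(0)=0$. The strict contactomorphism
$$(x,y,z)\mapsto(x-h'(y),\ y,\ z+h(y)-yh'(y))$$
takes $\Gamma_w$ to $\Gamma_{w+h}$, and it fixes $K$ when $h(0)=h'(0)=0$. We may therefore assume that $\Lambda_0=\Gamma_{y^3/3}$ in the chart. The front of this arc is a right cusp.

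Near the origin, the correspondence $w\mapsto\Gamma_{y^3/3+w}$ comes from a one-jet chart for $\Lambda_0$, which we extend to a thin standard neighbourhood of the whole knot. A Legendrian knot close to $\Lambda_0$ is then the one-jet of a small function on $\Lambda_0$, and it misses $K$ exactly when this function is non-zero at the double point. By linear interpolation, its isotopy class in $Y\setminus K$ only depends on the sign of that value. We call the two resulting links the \textbf{resolutions} of $\Lambda_0\cup K$.

To draw them, take a compactly supported $C^2$-small function $\beta$ that is a positive constant on $[-1,1]$. The unions of the $x$-axis with $\Gamma_{y^3/3-\beta}$ and with $\Gamma_{y^3/3+\beta}$ have the fronts
\begin{equation}\label{eq:resolutions}
\sigma_1r_2\quad\text{and}\quad\sigma_2r_1,
\end{equation}
respectively. In both, the middle one of the three left ends and the unique right end belong to $K$. Two comments are in order.
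\begin{itemize}
\item The contact dilations $(x,y,z)\mapsto(s^2x,sy,s^3z)$ preserve the $x$-axis and $\Gamma_{y^3/3}$. Hence, any compactly supported construction with the model tangles \eqref{eq:resolutions} in $\R^3$ can be scaled to fit inside the given chart.
\item Before normalising $\Lambda_0$, we are free to compose the chart with $(x,y,z)\mapsto(x,-y,-z)$, which interchanges the resolutions, and with $(x,y,z)\mapsto(-x,-y,z)$, which preserves the resolutions but reverses $K$. We may thus assume that a prescribed resolution is $\sigma_1r_2$ and, at the same time, that inserting $Z$ into the $x$-axis is a positive stabilisation of $K$.
\end{itemize}

\subsection{Transferring stabilisations to an arc}

Recall that the isotopy class of a stabilised link does not depend on where along its components the zig-zags are placed. In particular, the class of $\Lambda\cup K^\sharp$ is determined by that of $\Lambda\cup K$.

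\begin{prop}\label{prop:arc}
Let $\Lambda\cup K$ and $\Lambda'\cup K$ be the two resolutions of a double point, in either order. There is a Legendrian link $\Lambda^*\cup K^*$ isotopic to $\Lambda\cup K^\sharp$, and an embedded compact Legendrian arc $\eta$ from $\Lambda^*$ to $K^*$ with interior disjoint from both, such that:
\begin{enumerate}
\item $\eta$ is stabilised in $Y\setminus(\Lambda^*\cup K^*)$; and
\item for every neighbourhood $V$ of $\eta$ there is a Legendrian knot $\Lambda_V\subset Y\setminus K^*$, with $\Lambda_V\setminus V=\Lambda^*\setminus V$, for which $\Lambda_V\cup K^*$ is Legendrian isotopic to $\Lambda'\cup K^\sharp$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose the chart as above, so that $\Lambda\cup K$ is $\sigma_1r_2$ and $\Lambda'\cup K$ is $\sigma_2r_1$. The components of $K$ that do not enter the chart are stabilised outside of it, and play no further role.

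Consider the pair of facing cusps and the clasp
$$H=r_1l_1\quad\text{and}\quad C=l_2\sigma_1\sigma_3r_2.$$
For a tangle $P$ with two ends on each side, put
$$\langle P\rangle=\sigma_1P^+r_1,$$
where $P^+$ is $P$ with an additional strand running above it. In other words, all indices in $P$ are increased by one. In the tangles below, the two left ends of $P$ belong to the knot and its two right ends belong to $K$.

\emph{Step (1): One stabilisation turns the crossing change into a clasp.} By definition,
$$\langle H\rangle=(\sigma_1r_2)(l_2r_1).$$
This is $\sigma_1r_2$ with $Z$ inserted into the right end of $K$. Using F--0 and F--I we also get
$$\langle C\rangle=\sigma_1l_3\sigma_2\sigma_4r_3r_1\simeq l_3\,(\sigma_1\sigma_2r_1)\,\sigma_2r_1\simeq(l_3r_2)(\sigma_2r_1).$$
This is $\sigma_2r_1$ with $Z$ inserted into the left end of $K$. So $\langle H\rangle$ and $\langle C\rangle$ represent $\Lambda\cup K$ and $\Lambda'\cup K$ after one positive stabilisation of $K$.

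\emph{Step (2): The other two stabilisations are moved across the clasp.} For $P\in\{H,C\}$, the right ends of $P$ are the two branches of a left cusp of $K$, and hence are oppositely oriented. Replacing $P$ by $PZ_2$ therefore stabilises $K$ once more with each sign. By F--III, followed by F--II applied to $P\sigma_1$, we have
$$PZ_2\simeq P\sigma_1Z^{(2)}\sigma_1\simeq Z^{(2)}P\sigma_1^2.$$
In addition, $Z^{(2)}H\simeq H$ by F--II. We conclude that
\begin{align*}
\Lambda\cup K^\sharp&\quad\text{is represented by}\quad\langle H\sigma_1^2\rangle,\\
\Lambda'\cup K^\sharp&\quad\text{is represented by}\quad\langle Z^{(2)}C\sigma_1^2\rangle.
\end{align*}

\emph{Step (3): The arc.} Let $\Lambda^*\cup K^*$ be the link given by $\langle H\sigma_1^2\rangle$. The right cusp of $H$ belongs to $\Lambda^*$, its left cusp belongs to $K^*$, and the region between them contains no strands. Join the two cusps by a Legendrian arc $\eta$ in this region whose front is $Z$. Then (1) holds.

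For (2), take a small $\epsilon>0$. Delete a small neighbourhood of the cusp of $\Lambda^*$ at which $\eta$ starts, and continue the two loose ends along the translates of $\eta$ by $\pm\epsilon$ in the $z$-direction. Prolong these two strands slightly past the end of $\eta$, until their fronts have crossed the two branches of the left cusp of $K^*$. Finally, join them by a right cusp between these branches. Call the resulting knot $\Lambda_V$. For small $\epsilon$, the entire modification takes place inside $V$. It replaces $H$ by $Z^{(2)}C$, and so $\Lambda_V\cup K^*$ is isotopic to $\Lambda'\cup K^\sharp$ by Step (2).
\end{proof}

\section{Products of stabilised arcs (Proof of Theorems \ref{thm:complement} and \ref{thm:loose})}

\subsection{Moving a loose chart off a stabilised arc}

The next lemma is where the idea from \cite{DG} enters. The device of moving a loose Legendrian away from a ball is also used in \cite[Section 2]{CMP}.

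\begin{lem}\label{lem:avoid}
Let $\Lambda$ be a Legendrian knot in a contact three-manifold $M$. Let $\eta\cong[0,1)$ be a properly embedded Legendrian ray in $M$ that meets $\Lambda$ precisely in its initial point, and that is stabilised in $M\setminus\Lambda$. If $\Lambda\times0_\R$ is loose in $M\times T^*\R$, then it has a loose chart whose closure is compact and disjoint from $\eta\times0_\R$.
\end{lem}
\begin{proof}
Write $L=\Lambda\times0_\R$ and $E=\eta\times0_\R$. Both are closed subsets, and they intersect in the line $\partial E$.

Choose loose charts $B\Subset B'\Subset B''$ for $L$. A compactly supported isotopy of the plane $B''\cap L$ shrinks the compact set $\overline{B'}\cap L$ into a small disc that misses $\partial E$. By Legendrian isotopy extension, it extends to a contact isotopy of $M\times T^*\R$ that preserves $L$. After replacing the charts by their images, we may thus assume that $B'\cap\partial E=\emptyset$.

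Identify $(B',B'\cap L)$ smoothly with $(\R^5,\R^2)$. The closed subset $E\cap B'$ is disjoint from $\R^2$, and hence from a small ball around the origin. Let $\psi_t$ be the flow of the radial vector field, cut off outside of a large round ball that contains $\overline B$. This flow is compactly supported in $B'$ and preserves $L$. For large $t$, the image of the small ball contains $\overline B$, and then
$$\psi_t(E)\cap\overline B=\emptyset.$$

Now consider the contact manifold $X=(M\times T^*\R)\setminus L$. The Legendrian plane $E\setminus\partial E$ is properly embedded in $X$, and it is loose there since $\eta$ is stabilised in $M\setminus\Lambda$. The support of $\psi_t$ meets $E$ in a compact set that is disjoint from $\partial E$. Therefore $\psi_t$ restricts to a compactly supported smooth isotopy of this plane inside $X$. Corollary \ref{cor:move}, with $F=\overline B\cap X$, gives a compactly supported contactomorphism $\phi$ of $X$ that moves the plane off $\overline B$.

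Extend $\phi$ by the identity over $L$. Then $\phi(E)\cap\overline B=\emptyset$, and $\phi^{-1}(B)$ is the required loose chart.
\end{proof}

\subsection{Passing through the link}

\begin{prop}\label{prop:crossing}
Let $\Lambda\cup K$ and $\Lambda'\cup K$ be the two resolutions of a double point, and consider the links $\Lambda\cup K^\sharp$ and $\Lambda'\cup K^\sharp$. If $\Lambda\times0_\R$ is loose in $(Y\setminus K^\sharp)\times T^*\R$, then so is $\Lambda'\times0_\R$.
\end{prop}
\begin{proof}
By isotopy extension and \eqref{eq:lift}, the hypothesis and the conclusion only depend on the Legendrian isotopy classes of the two links. Take $\Lambda^*$, $K^*$ and $\eta$ from Proposition \ref{prop:arc}, and set $M=Y\setminus K^*$. Then $\Lambda^*\times0_\R$ is loose in $M\times T^*\R$, and $\eta\cap M$ is a ray as in Lemma \ref{lem:avoid}. Let $B$ be a loose chart provided by that lemma.

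The projection of $\overline B\cap(M\times0_\R)$ to $M$ is compact. It is disjoint from the whole of $\eta$, since the endpoint on $K^*$ does not belong to $M$. Its complement $V\subset Y$ is thus a neighbourhood of $\eta$, and $B\cap(V\times0_\R)=\emptyset$. It follows that
$$B\cap(\Lambda_V\times0_\R)=B\cap(\Lambda^*\times0_\R),$$
so $B$ is a loose chart for $\Lambda_V\times0_\R$ as well. Since $\Lambda_V\cup K^*$ is isotopic to $\Lambda'\cup K^\sharp$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loose}]
Destabilise $\Lambda$ in $Y$, perturb the result so that it misses $K$, and put back a very small zig-zag. This gives a knot $\Lambda_0$ that is Legendrian isotopic to $\Lambda$ in $Y$ and is stabilised in $Y\setminus K$. We may form $K^\sharp$ away from this zig-zag, so the conclusion of the theorem holds for $\Lambda_0\cup K$.

Choose a Legendrian isotopy $\Lambda_t\subset Y$ from $\Lambda_0$ to $\Lambda_1=\Lambda$. Contact vector fields span the tangent space at every point. After a generic perturbation, the track $S^1\times[0,1]\to Y$ is therefore transverse to $K$, with its finitely many intersections occurring at different times. At each such time, $\Lambda_t$ meets $K$ in one point with distinct tangent lines, and the link changes from one resolution to the other. In between, its isotopy class is constant. The theorem follows by applying Proposition \ref{prop:crossing} once for each intersection.
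\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complement}]
Choose a contact embedding of the standard $\R^3$ into $Y$, away from $K$ and from its stabilisations. Let $U\subset\R^3$ be the standard unknot, with front $z=\pm(1-x^2)^{3/2}$. It is a classical fact that a Legendrian knot in the complement of an overtwisted disc is stabilised; see e.g.~\cite[Section 4]{MNPS}. As $Y$ is connected and overtwisted, and $U$ can be shrunk and moved off an overtwisted disc, $U$ is stabilised in $Y$. By Theorem \ref{thm:loose}, $U\times0_\R$ has a relatively compact loose chart $B$ in $(Y\setminus K^\sharp)\times T^*\R$. Choose $T$ so that $B\subset\{|q|<T\}$.

Let $h\ge0$ be a smooth, convex and proper function that vanishes on $[-T,T]$. The front
$$z=\pm\left(1-x^2-h(q)\right)^{3/2}$$
defines a Legendrian sphere in the Darboux chart $\R^3\times T^*\R=J^1\R^2$. Interpolating linearly between $h$ and $q^2$ shows that this sphere is the standard unknot. It coincides with $U\times0_\R$ over $\{|q|<T\}$, and so $B$ is a loose chart for it. Theorem \ref{thm:cmp} now implies that $(Y\setminus K^\sharp)\times T^*\R$ is overtwisted.

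An overtwisted disc is compact, and thus lies in $(Y\setminus\nu)\times T^*\R$ for a sufficiently thin closed standard neighbourhood $\nu$ of $K^\sharp$. Any contact surgery on $K^\sharp$ can be performed inside $\nu$, which proves the last claim.
\end{proof}

\section{Constructing tight manifolds with overtwisted products}\label{sec:examples}

It remains to find a knot $K$ in an overtwisted manifold for which Legendrian surgery on $K^\sharp$ is tight. Tight surgeries on non-loose negative torus knots are treated in general in \cite{Matkovic}. We verify the one case that we need directly from the following two results.

Normalise the three-dimensional invariant of plane fields by $d_3(S^3,\xi_{st})=0$. Write $\mathfrak t_\xi$ for the spin$^c$ structure of $\xi$, and $d$ for the Heegaard Floer correction term. Let $U_1,\ldots,U_5\subset(S^3,\xi_{st})$ be coherently oriented Legendrian push-offs of the $\tb=-1$ unknot.

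\begin{thm}[{\cite[Theorem 1.2]{LS3}}]\label{thm:ls}
Let $r_1,r_2,r_3\in(0,1)$ be rational numbers with $r_1+r_2+r_3>1$. Let $(M,\xi)$ be the result of any contact surgery on $U_1,\ldots,U_5$ with the contact coefficients
$$+1,\quad+1,\quad-1/r_1,\quad-1/r_2,\quad-1/r_3.$$
If $d_3(\xi)=d(M,\mathfrak t_\xi)$, then the Ozsv\'ath--Szab\'o invariant of $\xi$ is non-zero, and hence $\xi$ is tight.
\end{thm}

\begin{thm}[\cite{OSrational}, see also \cite{OwensStrle}]\label{thm:d}
Let $J$ be a positive torus knot with symmetrised Alexander polynomial $\sum_ja_jt^j$, and let $N>0$ and $0\le s\le N/2$ be integers. Suppose that $\mathfrak t$ is the restriction to $S^3_N(J)$ of a spin$^c$ structure on the trace of the surgery whose first Chern class evaluates to $\pm(N-2s)$ on a generator of $H_2$. Then
$$d(S^3_N(J),\mathfrak t)=\frac{(N-2s)^2-N}{4N}-2\sum_{j\ge1}j\,a_{s+j}.$$
\end{thm}

Let $(Y,\xi_0)$ be obtained from $(S^3,\xi_{st})$ by contact $(+1)$-surgery on $U_1$ and $U_2$, together with Legendrian surgery on the following five knots:
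\begin{itemize}
\item $J_1=S_+U_3$, and the negative stabilisation $J_2$ of a push-off of $J_1$;
\item $J_3=S_-^2U_4$, and two push-offs $J_4$ and $J_5$ of $J_3$.
\end{itemize}
By the algorithm in \cite{DGS}, the first item is a contact $(-5/3)$-surgery on $U_3$, and the second is a contact $(-7/3)$-surgery on $U_4$. Denote the image of $U_5$ by $K\subset Y$. The following is proved in Appendix \ref{app}.

\begin{lem}\label{lem:invariants}
The manifold $Y$ is $S^3$, and $K$ is the torus knot $T_{5,-7}$. Moreover,
$$d_3(\xi_0)=2,\qquad\tb(K)=-35,\qquad\rot(K)=16.$$
\end{lem}

The only tight contact structure on $S^3$ is the standard one \cite{Eliashberg}, so $\xi_0$ is overtwisted.

\begin{prop}\label{prop:tight}
For $m\ge0$, let $(M_m,\zeta_m)$ be the result of Legendrian surgery on $S_+^mS_-K\subset(Y,\xi_0)$. Then $M_m=S^3_{-N}(T_{5,-7})$ with $N=m+37$, and the Ozsv\'ath--Szab\'o invariant of $\zeta_m$ is non-zero.
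\end{prop}
\begin{proof}
By Lemma \ref{lem:invariants}, the surgery knot has
$$\tb=-36-m=1-N\quad\text{and}\quad\rot=15+m=N-22.$$
This identifies $M_m$. The first Chern class of the Weinstein cobordism from $Y$ to $M_m$ evaluates to $\pm(N-22)$ on a generator of square $-N$. Hence
$$d_3(\zeta_m)=d_3(\xi_0)+\frac14\left(-\frac{(N-22)^2}{N}+3-2\right)=2-\frac{(N-22)^2-N}{4N}.$$

On the other hand, Theorem \ref{thm:d} applies to $\mathfrak t_{\zeta_m}$ on $-M_m=S^3_N(T_{5,7})$, with $s=11$. The leading term of the Alexander polynomial of $T_{5,7}$ is $t^{12}$, so that $\sum_{j\ge1}j\,a_{11+j}=1$. As $d$ changes sign with the orientation, we get
$$d(M_m,\mathfrak t_{\zeta_m})=2-\frac{(N-22)^2-N}{4N}=d_3(\zeta_m).$$

Finally, Legendrian surgery on an $(m+1)$-fold stabilisation of $U_5$ is a contact $-(m+2)$-surgery on $U_5$. Theorem \ref{thm:ls} therefore applies, with $(r_1,r_2,r_3)=(3/5,\,3/7,\,1/(m+2))$.
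\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $m\ge2$ we have $S_+^mS_-K=(S_+^{m-2}K)^\sharp$. The manifold $M_m$ is tight by Proposition \ref{prop:tight}, whereas $M_m\times T^*\R$ is overtwisted by Theorem \ref{thm:complement}. By Section \ref{sec:products}, $M_m\times\C$ is then overtwisted for every choice of contact form. An overtwisted disc is compact, and so it lies in $M_m\times D^2(R)$ for all large $R$. This settles the first family.

For the second, let $\nu$ be a standard neighbourhood of $K$ that contains the three stabilisations of $K^\sharp$. The surgery turns $\nu$ into a solid torus in $M_2$. By \cite{Myers}, there is a knot $J\subset M_2$ with hyperbolic complement. Isotope it off this solid torus and make it Legendrian, so that it can be regarded as a knot in $Y\setminus\nu$. For $n\ge2$, let $M_n'$ be the result of Legendrian surgery on $S_+^nS_-J\subset M_2$.

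Legendrian surgery preserves the non-vanishing of the Ozsv\'ath--Szab\'o invariant \cite{OScontact}, so $M_n'$ is tight. Since $M_n'$ is also the Legendrian surgery on the link $(K\cup S_+^{n-2}J)^\sharp\subset Y$, its product is overtwisted as before. By Thurston's hyperbolic Dehn surgery theorem \cite{Thurston}, $M_n'$ is hyperbolic for large $n$, and the volumes converge strictly from below to that of $M_2\setminus J$. Hence infinitely many of these manifolds are distinct.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:liouville}]
Let $\dim W=2k$. Repeated use of \eqref{eq:cmp}, starting from $M\times\C$, shows that $M\times\C^k$ is overtwisted. So is then $M\times B$ for some ball $B\subset\C^k$. Expanding a Darboux ball by the Liouville flow gives a symplectic embedding $B\to W$. The pull-back of $\lambda$ differs from the standard Liouville form by an exact form, and \eqref{eq:reeb} yields a contact embedding $M\times B\to M\times W$.
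\end{proof}

\appendix
\section{Classical invariants of the surgery diagram}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:invariants}]
Order the surgery curves as $U_1,U_2,J_1,\ldots,J_5$, and let $\mathbf1=(1,\ldots,1)^T$. The vector of rotation numbers is
$$\mathbf r=(0,0,1,0,-2,-2,-2)^T,$$
and the vector of linking numbers with $U_5$ is $-\mathbf1$. The linking matrix, with the smooth framings on the diagonal, is $A=D-\mathbf1\mathbf1^T$, where
$$D=(1)\oplus(1)\oplus\begin{pmatrix}-2&-1\\-1&-3\end{pmatrix}\oplus\begin{pmatrix}-3&-2&-2\\-2&-3&-2\\-2&-2&-3\end{pmatrix}.$$
The matrix $D$ has determinant $-35$ and signature $-3$. Put
$$\mathbf u=D^{-1}\mathbf1=\left(1,1,-\tfrac25,-\tfrac15,-\tfrac17,-\tfrac17,-\tfrac17\right)^T.$$
Then
$$\mathbf1^T\mathbf u=\tfrac{34}{35},\qquad\mathbf r^T\mathbf u=\tfrac{16}{35},\qquad\mathbf r^TD^{-1}\mathbf r=-\tfrac35-\tfrac{12}7=-\tfrac{81}{35}.$$
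The determinant $\det(D-t\mathbf1\mathbf1^T)=-35+34t$ does not vanish for $t\in[0,1]$. Hence $A$ has signature $\sigma=-3$ and determinant $-1$. Further, $A^{-1}=D^{-1}+35\,\mathbf u\mathbf u^T$, from which we obtain
$$A^{-1}\mathbf1=35\,\mathbf u\quad\text{and}\quad\mathbf r^TA^{-1}\mathbf r=\frac{-81+256}{35}=5.$$

There are seven surgery curves, two of which have contact coefficient $+1$. In our normalisation, the formula from \cite[Corollary 3.6]{DGS} reads
$$d_3(\xi_0)=\tfrac14\left(\mathbf r^TA^{-1}\mathbf r-3\sigma-2\cdot7\right)+2=2.$$
The formulas from \cite[Lemma 6.6]{LOSS} give
$$\tb(K)=-1-\mathbf1^TA^{-1}\mathbf1=-35\quad\text{and}\quad\rot(K)=0-\mathbf r^TA^{-1}(-\mathbf1)=16.$$

The knots $U_i$ are fibres of a Hopf fibration, and their contact framings agree with the fibre framing. Consequently, $Y$ is Seifert fibred over $S^2$ with two exceptional fibres, of multiplicities $5$ and $7$, and $K$ is a regular fibre whose contact framing is the fibre framing. Since $|\det A|=1$, the lens space $Y$ is $S^3$. Thus $K$ is $T_{5,\pm7}$, with fibre framing $\pm35$, and the sign is determined by $\tb(K)=-35$.
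\end{proof}

\end{document}
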